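# The $k^2$ conjecture for Neumann eigenvalues of convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Neumann eigenvalues of a bounded convex domain, in any dimension, satisfy $\mu_k\le k^2\mu_1$ for every $k$, and we determine all cases of equality. This was previously known only for $k\le3$. We also prove $\mu_{k+1}\le4\mu_k$, which settles a conjecture of Funano with the best constant, and $\mu_k\le C(k/l)^2\mu_l$ for $k\ge l\ge1$ with an absolute constant $C$. All three inequalities hold on compact weighted manifolds with nonnegative Bakry–Émery curvature and on compact $\mathrm{RCD}(0,N)$ spaces.

## 1. Introduction

Let $0=\mu_0<\mu_1\le\mu_2\le\cdots$ be the Neumann eigenvalues of a bounded convex domain $\Omega\subset\mathbb R^N$. For an interval, $\mu_k=k^2\mu_1$. The question whether $\mu_2\le4\mu_1$ for all convex domains goes back to Ashbaugh and Benguria [AB93] and is Problem 10 in [A]. The AIM problem list [AIM, Conjecture 3.2], in an entry attributed to Henrot, records it together with the general conjecture $\mu_k\le k^2\mu_1$.

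The best previous results are as follows.

* Tang and Zhang [TZ] proved $\mu_2\le4\mu_1$ and $\mu_3\le9\mu_1$ for convex domains.
* For general $k$, Liu [L] proved $\mu_k\le(16e/(e-1))^2k^2\mu_1\approx641k^2\mu_1$, improving work of Funano and Shioya [FS]. His theorem covers nonnegative Bakry–Émery curvature and nonnegatively curved Alexandrov spaces.
* For consecutive eigenvalues of convex domains, Funano proved $\mu_{k+1}\le CN^4\mu_k$. He conjectured a bound independent of the dimension; see [F1].
* For arbitrary $k\ge l\ge1$, Funano [F2] proved $\mu_k\le CN^{10}(k/l)^2\mu_l$ for convex domains.

Throughout this paper, $(M,m)$ is one of the following:

* **(a)** a bounded convex domain in $\mathbb R^N$ with Lebesgue measure;
* **(b)** a compact connected Riemannian manifold with convex or empty boundary, with $dm=e^{-V}d\mathrm{vol}$, $V$ smooth and $\mathrm{Ric}+\nabla^2V\ge0$;
* **(c)** a compact $\mathrm{RCD}(0,N)$ space, $N<\infty$, other than a point.

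Let $A$ be the self-adjoint operator of the form $\int|\nabla f|^2dm$ on $H^1(M)$. Its eigenvalues, with multiplicity, are $0=\mu_0<\mu_1\le\cdots$.

**Theorem A.** *For every $k\ge2$,*
$$\mu_k\le k^2\mu_1 .$$
*If equality holds, then $|\nabla u|^2+\mu_1u^2$ is constant for every eigenfunction $u$ with eigenvalue $\mu_1$. For a convex domain with $N\ge2$, equality holds if and only if the domain is congruent to a cylinder $(0,L)\times\Omega'$ with $\mu_1(\Omega')\ge k^2\pi^2/L^2$.*

**Theorem B.** *For every $k\ge1$, $\ \mu_{k+1}\le4\mu_k$.*

**Theorem C.** *There is an absolute constant $C$ such that $\mu_k\le C(k/l)^2\mu_l$ for all $k\ge l\ge1$.*

Thin boxes show that, in every dimension, the constant $k^2$ in Theorem A and the exponent $2$ in Theorem C are optimal. They also give equality in Theorem B for $k=1$.

**Method.** Tang and Zhang use polynomials in a first eigenfunction $u$ as test functions. We instead normalize $\mu_1=1$, introduce polar coordinates $(r,\theta)$ for the pair $(u,|\nabla u|)$, and use the functions $r^{k^2/2}f(\theta)$. This gives a Sturm–Liouville problem for $f$ whose coefficients satisfy a closed system of differential inequalities.

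We count its oscillations with a Prüfer angle. The use of such an angle together with $|\sin k\theta|\le k|\sin\theta|$ comes from Ashbaugh and Benguria's work on one-dimensional Schrödinger operators [AB89]. In higher dimensions there is an additional error term. The exponent $k^2/2$ and a nonlinear change of the angle turn it into a sum of squares.

The proofs of Theorems B and C are independent of the proof of Theorem A.

## 2. Preliminaries

We use the usual first-order calculus. Locally Lipschitz functions of finitely many elements of $H^1\cap L^\infty$ belong to $H^1$, the chain rule holds, and gradients agree a.e. on a set where the functions agree. Integrals with no measure indicated are taken with respect to $m$.

In all three settings the heat semigroup $P_t=e^{-tA}$ maps $L^2$ to $L^\infty$ for $t>0$, and
$$|\nabla P_tf|\le P_t|\nabla f|\qquad(f\in H^1).\tag{1}$$
The first fact is classical in (a) and (b), and follows from [JLZ] in (c). For (1), see [W] in case (b) and [S] in case (c). The closure of a convex domain is a special case of (c); see [AGS]. The curvature hypothesis is used only through the following lemma.

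**Lemma 1.** *Let $Au=\lambda u$ and $w=|\nabla u|$. Then $u,w\in H^1\cap L^\infty$, and for $\zeta\in H^1$,*
$$\int\nabla u\cdot\nabla\zeta=\lambda\int u\zeta,\tag{2}$$
$$\int\nabla w\cdot\nabla\zeta\le\lambda\int w\zeta\qquad\text{if }\zeta\ge0.\tag{3}$$

*Proof.* We have $e^{-\lambda t}u=P_tu$ and, by (1), $e^{-\lambda t}w\le P_tw$. So $u$ and $w$ are bounded, and $t^{-1}\langle w-P_tw,\zeta\rangle\le\lambda\langle w,\zeta\rangle$ for $0\le\zeta\in L^2$. Taking $\zeta=w$ and $t\to0$ gives $w\in H^1$ by the spectral theorem. Letting $t\to0$ for general $\zeta$ gives (3). Equation (2) is the eigenvalue equation. ∎

Rescaling the metric allows us to normalize any one positive eigenvalue to be $1$.

## 3. Proof of Theorem A

Fix $k\ge2$, normalize $\mu_1=1$, and let $Au=u$ with $u\ne0$. Put
$$w=|\nabla u|,\qquad r=\sqrt{u^2+w^2},\qquad p=k^2/2 .$$
The main work is to prove the following.

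**Proposition 2.** *If $r$ is not constant, then $\mu_k<k^2$.*

### 3.1. Reduction to one dimension

On $\{r>0\}$ define $\theta\in[0,\pi]$ by $u=-r\cos\theta$ and $w=r\sin\theta$. We also write $\theta$ for the variable on $(0,\pi)$, and set
$$\alpha=\sin\theta\cos\theta,\qquad\gamma=\sin^2\theta,\qquad\kappa=k^2\gamma-1=2p\gamma-1 .$$
On $\{w>0\}$ define the vector fields
$$n=\frac{\nabla u}{w},\qquad\xi=\frac{\nabla w+un}{w}.$$
(On an interval with weight $e^{-V}$, one has $\xi=\nabla V$.) Since $\nabla u=wn$ and $\nabla w=w\xi-un$, the chain rule gives, on $\{w>0\}$,
$$\nabla\big(r^jf(\theta)\big)=r^j\big(f'(\theta)(n+\alpha\xi)+j\gamma f(\theta)\xi\big).\tag{4}$$

Let $m_0,m_1,m_2$ be the images under $\theta:\{w>0\}\to(0,\pi)$ of the measures
$$r^{2p}\,dm,\qquad r^{2p}\,(n\cdot\xi)\,dm,\qquad r^{2p}|\xi|^2\,dm .$$
They are locally finite on $(0,\pi)$, because $r|\xi|\le(|\nabla w|+|u|)/\sin\theta$. The matrix measure $\begin{pmatrix}m_0&m_1\\m_1&m_2\end{pmatrix}$ is positive semidefinite.

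We have $\nabla(r^2)=2w^2\xi$ on $\{w>0\}$ and $\nabla(r^2)=0$ a.e. on $\{w=0\}$. Hence
$$m_2\ne0\quad\text{if $r$ is not constant.}\tag{5}$$

**Lemma 3.** *There are right-continuous functions $J,H$ of locally bounded variation and a Radon measure $\sigma\ge0$ on $(0,\pi)$ such that*
$$m_0+\alpha m_1=J\,d\theta,\qquad m_1+\alpha m_2=H\,d\theta,\qquad dJ=\kappa m_1,\qquad dH=\kappa m_2+\sigma.\tag{6}$$

*Proof.* Let $\phi\in C_c^\infty(0,\pi)$, $\chi=r^{2p}\phi(\theta)$ and $\zeta=\chi/w$. Extended by zero, $\chi$ and $\zeta$ are $C^1$ functions of $(u,w)$. With $y=u/w=-\cot\theta$ we have, on $\{w>0\}$,
$$w\nabla\zeta=\nabla\chi-\chi\xi+y\chi n,\qquad\nabla y=(1+y^2)n-y\xi .$$
Consequently
$$\nabla u\cdot\nabla\zeta-u\zeta=n\cdot(\nabla\chi-\chi\xi),$$
$$\nabla w\cdot\nabla\zeta-w\zeta=\xi\cdot(\nabla\chi-\chi\xi)-n\cdot\big(\nabla(y\chi)-y\chi\xi\big).$$
By (2), $\int n\cdot(\nabla\chi-\chi\xi)=0$. The same holds for $y\chi$, which has the same form as $\chi$. By (3), it follows that $\int\xi\cdot(\nabla\chi-\chi\xi)\le0$ when $\phi\ge0$.

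By (4), $\nabla\chi-\chi\xi=r^{2p}(\phi'(n+\alpha\xi)+\kappa\phi\xi)$. Thus, in distributions,
$$(m_0+\alpha m_1)'=\kappa m_1,\qquad(m_1+\alpha m_2)'\ge\kappa m_2 .$$
A positive distribution is a measure, and a distribution whose derivative is a measure is a function of locally bounded variation. ∎

Put $B=J+\alpha H$, so that $B\,d\theta=m_0+2\alpha m_1+\alpha^2m_2\ge0$. By Cauchy–Schwarz, the density of the absolutely continuous part of $m_0$ satisfies
$$J^2\le B\,\frac{dm_0}{d\theta}\quad\text{a.e.}\tag{7}$$

For $I=[\varepsilon,\pi-\varepsilon]$ and $\mu\in\mathbb R$, define a continuous quadratic form on $H^1(I)$ by
$$Q_\mu(f)=\int_I\big(Bf'^2+2p\gamma Hff'\big)\,d\theta+\int_If^2\,\big(p^2\gamma^2\,dm_2-\mu\,dm_0\big).$$

**Lemma 4.** *Suppose $0<\varepsilon\le\arctan(2/k)$ and $Q_{k^2}$ is negative definite on a subspace of $H^1(I)$ of dimension $k+1$. Then $\mu_k<k^2$.*

*Proof.* By density we may take the subspace inside $C^1(I)$. Extend each $f$ continuously to $[0,\pi]$, by a multiple of $|\cos\theta|^p$ on each end interval. Put $F=r^pf(\theta)\in H^1(M)$.

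By (4), the integral of $|\nabla F|^2-k^2F^2$ over $\{\theta\in I\}$ equals $Q_{k^2}(f)$. On each end region $F$ is a multiple of $|u|^p$, so there $|\nabla F|=p|\tan\theta||F|\le k|F|$. On $\{r=0\}$ both $F$ and $\nabla F$ vanish a.e. Hence
$$\int\big(|\nabla F|^2-k^2F^2\big)\le Q_{k^2}(f)<0\qquad(f\ne0).$$
The linear map $f\mapsto F$ is therefore injective on the subspace, and the min–max principle applies. ∎

### 3.2. The reduced problem is nondegenerate

**Lemma 5.** *On each compact subset of $(0,\pi)$, the functions $J$ and $B$ have positive lower bounds.*

*Proof.* It suffices to show that all their one-sided limits are positive. Replacing $u$ by $-u$ reflects $J$ and $B$ about $\pi/2$, so we consider only points of $(0,\pi/2]$.

*The point $\pi/2$.* The measure $m_1+\alpha m_2$ has no atoms and $\alpha(\pi/2)=0$, so $m_1$ has no atom at $\pi/2$. Thus $J$ and $B$ are continuous there, and (6) gives
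$$B(\pi/2)=J(\pi/2)=\lim_{\delta\downarrow0}\delta^{-1}m_0\big((\pi/2-\delta,\pi/2)\big).$$
Let $\zeta=\min\{(r/\eta-1)_+,1\}$ with $\eta>0$. Testing (2) with $\zeta\min\{u_-/\delta,1\}$ gives
$$\lim_{\delta\downarrow0}\frac1\delta\int_{\{-\delta<u<0\}}w^2\zeta=\int_{\{u<0\}}\big(|u|\zeta+\nabla u\cdot\nabla\zeta\big)\ge\int u_-\zeta-2\int_{\{\eta<r<2\eta\}}|\nabla r| .$$
As $\eta\to0$ the right side tends to $\int u_->0$. Fix $\eta$ for which it is positive. Since $w$ is bounded, the set $\{r>\eta,\ -\delta<u<0\}$ has measure at least $c\delta$ for small $\delta$, with $c>0$. On this set $0<\cos\theta<\delta/\eta$ and $r^{2p}>\eta^{2p}$. Hence $J(\pi/2)>0$.

*The function $J$ on $(0,\pi/2)$.* Let $E=\sin\theta\cos^{2p-1}\theta$. Then $\alpha E'=-\kappa E$, and (6) gives $d(JE)=E'm_0$. So $JE$ is first nondecreasing and then nonincreasing. It is positive just to the left of $\pi/2$, and it remains to prove that it is positive near $0$.

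Testing (2) with $u_-^j$, $j\ge1$, gives
$$\int_{\{u<0\}}|u|^{j-1}(u^2-jw^2)=0.\tag{8}$$
For $j=2p-1$ this says $\int_{\{u<0\}}r^{2p}E'(\theta)=0$. Since $JE$ vanishes at $\pi/2$,
$$(JE)(t)=-\int_{\{t<\theta<\pi/2\}}r^{2p}E'(\theta)=\int_{\{u<0,\ \theta\le t\}}r^{2p}E'(\theta).$$
The last set has positive measure for every $t>0$, since otherwise (8) fails for large $j$. As $E'>0$ near $0$, we get $(JE)(t)>0$ for small $t$.

*The function $B$ on $(0,\pi/2)$.* By (7), $1/B$ is now locally integrable. By (6),
$$dB=(\kappa+\alpha')H\,d\theta+\alpha\sigma .$$
So $B$ is the sum of a locally Lipschitz function and a nondecreasing one. If $B(t-)=0$, then $B(\theta)=O(t-\theta)$ as $\theta\uparrow t$, contradicting the integrability of $1/B$. Hence $B(t+)\ge B(t-)>0$. ∎

### 3.3. An ordinary differential equation

The measures in (6) may have singular parts. We remove them by a change of parameter.

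Let $\tau=d\theta+m_0+m_2+\sigma$. Inverting a distribution function of $\tau$ gives a nondecreasing $1$-Lipschitz map $s\mapsto\theta(s)$ from an open interval onto $(0,\pi)$ which pushes $ds$ forward to $\tau$. Atoms of $\tau$ correspond to intervals on which $\theta(s)$ is constant. A dot will denote $d/ds$.

Let $a_0,a_1,a_2,\varsigma$ be the densities of $m_0,m_1,m_2,\sigma$ with respect to $\tau$, evaluated at $\theta(s)$. These functions are bounded. The density of $d\theta$, evaluated in the same way, is $\dot\theta$.

Regard $J$ and $H$ as functions of $s$, interpolating linearly between their one-sided limits on the intervals corresponding to atoms. They are then Lipschitz, and $J$ and $J+\alpha H$ remain positive by Lemma 5. Equations (6) become, a.e.,
$$a_0+\alpha a_1=J\dot\theta,\qquad a_1+\alpha a_2=H\dot\theta,\qquad\dot J=\kappa a_1,\qquad\dot H=\kappa a_2+\varsigma .$$
Define
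$$v=H/J,\qquad D=1+\alpha v>0,\qquad\ell=\dot\theta/D\ge0,\qquad b=a_2/J-v^2\ell .$$
Solving for $a_1$ and $a_0$ gives
$$a_0=J(\ell+\alpha^2b),\qquad a_1=J(v\ell-\alpha b),\qquad a_2=J(v^2\ell+b).\tag{9}$$
We have $b\ge0$. Where $\ell>0$ this follows from $0\le a_0a_2-a_1^2=J^2D^2\ell b$, and where $\ell=0$ it follows from $a_2\ge0$. Moreover,
$$\dot J=\kappa J(v\ell-\alpha b),\qquad\dot v=\kappa Db+\varsigma/J.\tag{10}$$

From now on choose $\varepsilon$ so that $\varepsilon$ and $\pi-\varepsilon$ are not atoms of $\tau$, and let $[s_-,s_+]$ be the preimage of $I$. By (9),
$$Q_\mu(f)=\int_{s_-}^{s_+}J\Big[\ell\big((Df'+p\gamma vf)^2-\mu f^2\big)+b\big(p^2\gamma^2-\mu\alpha^2\big)f^2\Big]ds.\tag{11}$$

Consider the linear system
$$\begin{aligned}\dot f&=\ell(g-p\gamma vf),\\ \dot g&=\ell\big((1-p\gamma)vg-\mu f\big)+b\big(\kappa\alpha g+(p^2\gamma^2-\mu\alpha^2)f\big),\end{aligned}\tag{12}$$
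with $f(s_-)=1$ and $g(s_-)=0$. Its coefficients are bounded and measurable on $[s_-,s_+]$.

Since $|\dot f|$ is bounded by a multiple of $\dot\theta$, the solution $f$ is a Lipschitz function of $\theta$. Also $g=Df'+p\gamma vf$ a.e. where $\ell>0$. From (10) and (12),
$$\frac d{ds}(Jfg)=J\Big[\ell(g^2-\mu f^2)+b\big(p^2\gamma^2-\mu\alpha^2\big)f^2\Big],\tag{13}$$
which is the integrand in (11).

Define the continuous Prüfer angle $\varphi$ by
$$f=\rho\cos\varphi,\qquad g=-k\rho\sin\varphi,\qquad\rho>0,\qquad\varphi(s_-)=0 .$$

**Lemma 6.** *If $\varepsilon\le\arctan(2/k)$ and $\varphi(s_+)>k\pi$ for $\mu=k^2$, then $\mu_k<k^2$.*

*Proof.* By continuous dependence, $\varphi(s_+)>k\pi$ also holds for some $\mu<k^2$. Use the solution for this $\mu$.

Put $s_0=s_-$. For $1\le j\le k$, let $s_j$ be the first time at which $\varphi=(j-\frac12)\pi$. Let $s_{k+1}$ be the first time at which $\varphi=(k+\frac12)\pi$, or $s_+$ if there is none. Then $fg=0$ at $s_0,\dots,s_k$, and $fg\le0$ at $s_{k+1}$.

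The functions $f_j=f\,1_{[s_j,s_{j+1}]}$, $0\le j\le k$, are nonzero Lipschitz functions of $\theta\in I$, and $f_if_j=0$ for $i\ne j$. By (13), $Q_\mu(f_j)\le0$. So $Q_\mu\le0$ on their span. By (7) and Lemma 5, $m_0$ has full support. Hence $Q_{k^2}$ is negative definite on this span, and Lemma 4 applies. ∎

From now on $\mu=k^2$. Write $S=\sin\varphi$ and $C=\cos\varphi$. Since $k\rho^2\dot\varphi=g\dot f-f\dot g$, the system (12) gives
$$\dot\varphi=\omega\dot\theta+b\Big(\kappa\alpha SC+k\big(\alpha^2-\tfrac14k^2\gamma^2\big)C^2\Big),\qquad\omega:=\frac{k+vSC}{D}.\tag{14}$$

### 3.4. A modified angle

Treat $(\theta,v,\varphi)$ as independent variables, subject to $0<\theta<\pi$ and $D=1+\alpha v>0$. Put
$$h=\frac{k^2\gamma-S^2}{2kD}.$$
For fixed $\theta$, the variable $v$ ranges over an interval containing $0$. Since $h$ is bounded in $\varphi$, every solution of
$$\frac{d\varphi}{dv}=-h\tag{15}$$
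exists on this whole interval. Define $\psi(\theta,v,\varphi)$ to be the value at $v=0$ of the solution through $(v,\varphi)$. Then $\psi$ is smooth, and
$$\psi_\varphi>0,\qquad\psi_v=h\psi_\varphi,\qquad\psi(\theta,0,\varphi)=\varphi .$$

Every $\beta$ with $\sin^2\beta=k^2\sin^2\theta$ is a constant solution of (15). Uniqueness therefore gives two facts:

* **(P1)** For each such $\beta$, the numbers $\varphi-\beta$ and $\psi-\beta$ have the same sign.
* **(P2)** The function $h$ has the same sign as $k^2\sin^2\theta-\sin^2\psi$.

Let $X=\partial_\theta+\omega\partial_\varphi$.

**Lemma 7.** *We have $X\psi\ge k$, with strict inequality when $v\ne0$. Along the solution of (12), the function $\Sigma(s)=\psi(\theta(s),v(s),\varphi(s))-k\theta(s)$ satisfies, a.e.,*
$$\dot\Sigma=(X\psi-k)\dot\theta+\psi_\varphi\big(qb+h\varsigma/J\big),\tag{16}$$
*where*
$$2kq=(\kappa S+k\alpha C)^2+\tfrac12k^2(k^2-2)\gamma^2C^2.\tag{17}$$
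*In particular $q\ge0$, and $q>0$ wherever $h\ne0$.*

*Proof.* Let $Y=\partial_v-h\partial_\varphi$, so that $Y\psi=0$. The commutator is
$$[Y,X]=(\omega_v-h\omega_\varphi+h_\theta+\omega h_\varphi)\,\partial_\varphi .$$
Using $\gamma'=2\alpha$ and $\alpha'=1-2\gamma$, we find
$$\omega_v=\frac{SC-k\alpha}{D^2},\qquad\omega_\varphi=\frac{v(1-2S^2)}D,\qquad h_\theta=\frac{k\alpha-hv(1-2\gamma)}D,\qquad h_\varphi=-\frac{SC}{kD}.$$
Since $\alpha^2=\gamma(1-\gamma)$,
$$\begin{aligned}kD^2(\omega_v-h\omega_\varphi+h_\theta+\omega h_\varphi)&=v\big[k^2\alpha^2-(k^2\gamma-S^2)(C^2-\gamma)-S^2C^2\big]\\&=(k^2-1)\,v\,\gamma S^2 .\end{aligned}$$
Therefore
$$Y(X\psi)=[Y,X]\psi=\frac{(k^2-1)\gamma S^2\psi_\varphi}{kD^2}\;v .$$
Along any solution of (15), $X\psi$ is thus nonincreasing for $v<0$ and nondecreasing for $v>0$. It equals $k$ at $v=0$. The zeros of $S$ along the solution are isolated, because $h\ne0$ where $S=0$. This proves the first assertion.

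By (10), (14) and $\psi_v=h\psi_\varphi$, formula (16) holds with
$$2kq=2k\kappa\alpha SC+\big(2k^2\alpha^2-\tfrac12k^4\gamma^2\big)C^2+\kappa(k^2\gamma-S^2).$$
The identities $k^2\gamma-S^2=\kappa S^2+k^2\gamma C^2$ and $\alpha^2+\kappa\gamma=(k^2-1)\gamma^2$ turn this into (17). Finally, $q=0$ forces $C=\kappa=0$, and then $h=0$. ∎

### 3.5. Proof of Proposition 2

By (5), we can fix $t\in(0,\pi/(2k))$ such that $K=[t,\pi-t]$ has $m_2(K)>0$ and its endpoints are not atoms of $\tau$. Since $|\sin k\theta|<k\sin\theta$ on $(0,\pi)$, there is $\delta_0>0$ such that
$$|\sin(k\theta+x)|<k\sin\theta\qquad(\theta\in K,\ |x|\le\delta_0).$$
By (P2) and Lemma 7, $h>0$ and $q>0$ whenever $\theta\in K$ and $|\psi-k\theta|\le\delta_0$.

For $\theta(s)\in K$, consider the compact interval of all $\varphi$ with $|\psi(\theta(s),v(s),\varphi)-k\theta(s)|\le\delta_0$. Let $c_1(s)$ and $c_2(s)$ be the minima of $X\psi-k$ and of $\psi_\varphi q$ over this interval. These functions are continuous. We have $c_2>0$ and $c_1\ge0$, with $c_1>0$ where $v\ne0$. By (9),
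$$\int_{\{\theta(s)\in K\}}J(v^2\ell+b)\,ds=m_2(K)>0,$$
and hence
$$G:=\int_{\{\theta(s)\in K\}}(c_1\dot\theta+c_2b)\,ds>0 .$$
The numbers $t,\delta_0,G$ do not depend on $\varepsilon$.

For small $\varepsilon$ put $\beta=\arcsin(k\sin\varepsilon)$ and $\delta=k\varepsilon+\beta$. Choose $\varepsilon<\min\{t,\arctan(2/k)\}$ so small that $\delta<\min\{\delta_0,G/2\}$.

We follow the Lipschitz function $\Sigma$ through three ranges. In each we use the fact that $\Sigma$ cannot move downward through a band of values on which $\dot\Sigma\ge0$ a.e. By Lemma 7 and (P2), $\dot\Sigma\ge0$ a.e. where $|\sin\psi|\le k\sin\theta$.

1. *The range $\varepsilon\le\theta\le t$.* Initially $\varphi=0>-\beta$. By (P1), $\psi>-\beta$, so $\Sigma(s_-)>-\delta$. Whenever $-\delta\le\Sigma\le0$ we have $-\beta\le\psi\le k\theta<\pi/2$, and so $|\sin\psi|\le k\sin\theta$. Thus $\Sigma>-\delta$ throughout this range.

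2. *The range $\theta\in K$.* Whenever $|\Sigma|\le\delta_0$, (16) gives $\dot\Sigma\ge c_1\dot\theta+c_2b\ge0$. At the end of this range, therefore, $\Sigma\ge\min\{\delta_0,G-\delta\}>\delta$.

3. *The range $\pi-t\le\theta\le\pi-\varepsilon$.* Whenever $0\le\Sigma\le\delta$ we have $-\pi/2<-k(\pi-\theta)\le\psi-k\pi\le\beta$, and again $|\sin\psi|\le k\sin\theta$. Thus $\Sigma\ge\delta$ throughout this range.

At $s_+$ we obtain $\psi\ge k(\pi-\varepsilon)+\delta=k\pi+\beta$. By (P1), $\varphi(s_+)\ge k\pi+\beta>k\pi$. Lemma 6 now gives $\mu_k<k^2$. ∎

### 3.6. The remaining case, and equality

Suppose $r$ is constant, say $r=1$. Then $|\nabla u|^2=1-u^2$. For the Chebyshev polynomial $T_j$,
$$A\,T_j(u)=uT_j'(u)-(1-u^2)T_j''(u)=j^2T_j(u).$$
Moreover $T_j(u)\ne0$, since otherwise $u$ would take finitely many values and have zero gradient. So $0,1,4,\dots,k^2$ are eigenvalues, and $\mu_k\le k^2$. Together with Proposition 2, this proves the inequality and shows that equality forces $r$ to be constant.

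Now let $M=\Omega$ be a convex domain with $\mu_k=k^2$, and again take $r=1$. On a ball where $w>0$, the function $\theta=\arccos(-u)$ satisfies $|\nabla\theta|=1$ and $\Delta\theta=0$. Bochner's formula gives $\nabla^2\theta=0$. After a rigid motion, $u=-\cos x_1$ on this ball, and hence on $\Omega$ by analyticity.

Equation (2) now reads $\int_\Omega\partial_1(\zeta\sin x_1)=0$ for all $\zeta\in C_c^\infty(\mathbb R^N)$. So $1_\Omega$ is independent of $x_1$ in every slab $j\pi<x_1<(j+1)\pi$. By convexity the nonempty cross-sections coincide. Thus $\Omega$ is the product of an interval, whose length is a multiple of $\pi$, with a convex domain $\Omega'$. Since $\mu_1=1$, the length is $\pi$.

The eigenvalues of $(0,\pi)\times\Omega'$ are the numbers $j^2+\mu_i(\Omega')$ with $i,j\ge0$. Hence $\mu_1=1$ and $\mu_k=k^2$ hold exactly when $\mu_1(\Omega')\ge k^2$. This completes the proof of Theorem A. ∎

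## 4. Proof of Theorem B

Normalize $\mu_k=1$. Let $Au=u$ with $u\ne0$, and put $w=|\nabla u|$. We use fourth-moment estimates of the kind found in [TZ, Section 2]. The new step is to apply them to the third spectral moment of $u^2$, which removes the need for any orthogonality conditions. Set
$$U=\int u^4,\qquad G=\int w^4>0,\qquad K=\int w^2|\nabla w|^2,\qquad T=\int uw\,\nabla u\cdot\nabla w .$$
Test (2) with $u^3$ and $uw^2$, and (3) with $w^3$. This gives
$$\int u^2w^2=\frac U3,\qquad G+2T=\frac U3,\qquad K\le\frac G3 .$$
It follows that $G\le U$, because
$$0\le\int|u\nabla u+w\nabla w|^2=\frac U3+2T+K\le\frac23(U-G).$$

The function $u^2$ lies in the domain of $A$, and $A(u^2)=2(u^2-w^2)\in H^1$. Let $\nu$ be the spectral measure of $u^2$, and let $\nu_j=\int t^j\,d\nu(t)$. Then
$$\nu_1=\int|\nabla(u^2)|^2=\frac43U,\qquad\nu_2=4\int(u^2-w^2)^2=\frac43U+4G,$$
$$\nu_3=16\int|u\nabla u-w\nabla w|^2=16(G+K)\le\frac{64}3G .$$
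Hence $\nu_2-\nu_1=4G$ and $\nu_3-\nu_2\le\frac{52}3G-\frac43U\le16G$.

The spectrum of $A$ is contained in $[0,1]\cup[\mu_{k+1},\infty)$, where the cubic $t(t-1)(t-\mu_{k+1})$ is nonnegative. Integrating this cubic against $\nu$ gives
$$4G\,\mu_{k+1}=\mu_{k+1}(\nu_2-\nu_1)\le\nu_3-\nu_2\le16G .$$
Thus $\mu_{k+1}\le4$. ∎

## 5. Proof of Theorem C

We use the spectral embedding and its radial projection, in the spirit of Lee, Oveis Gharan and Trevisan [LOT]. The eigenvalue equation prevents the energy of the embedding from concentrating at small scales.

Replace $l$ by an index minimizing $\mu_j/j^2$ over $1\le j\le l$; this only strengthens the claim. After rescaling, $\mu_l=1$ and $\mu_j\ge(j/l)^2$ for $j\le l$. Let $(u_j)_{j\ge0}$ be an orthonormal eigenbasis, and put
$$\Phi=(u_1,\dots,u_l),\qquad R=|\Phi|,\qquad W=\Big(\sum_{j=1}^l|\nabla u_j|^2\Big)^{1/2},\qquad a=\min\{R,W\}.$$
Then $|\nabla R|\le W$ and $|A\Phi|\le R$. By (3), $\int|\nabla|\nabla u_j||^2\le\mu_j^2$. Therefore
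$$\int R^2=l,\qquad\frac l3\le\int W^2\le l,\qquad\int|\nabla W|^2\le l,\qquad\int|\nabla a|^2\le2l.\tag{18}$$

**Step 1: $\int a^2\ge c_0l$ with $c_0=6^{-5}$.** Let $\delta=1/36$ and $Z=(R^2+\delta^2W^2)^{1/2}$. Test the equation for $u_j$ with $u_jW/Z$, which is a Lipschitz function of $(\Phi,W)$, and sum over $j$. On $\{Z>0\}$,
$$\sum_j\nabla u_j\cdot\nabla\frac{u_jW}Z=\frac{W^3}Z+\frac{R\nabla R\cdot(R^2\nabla W-WR\nabla R)}{Z^3}\ge\frac{\delta^2W^5}{Z^3}-W|\nabla W| .$$
Hence
$$\int_{\{Z>0\}}\frac{\delta^2W^5}{Z^3}\le\int\big(W|\nabla W|+WR\big)\le2l .$$
This implies $\int_{\{R\le\delta W\}}W^2\le2^{5/2}\delta l\le l/6$. On the complementary set $a\ge\delta W$. By (18), $\int a^2\ge\delta^2l/6=c_0l$.

**Step 2: nonconcentration.** Fix $z\in\mathbb R^l\setminus\{0\}$ and $0<t\le\frac14$. Put
$$d=|\Phi-z|,\qquad\eta(d)=\Big(\frac{|z|}{\max\{d,t|z|\}}-2\Big)_+ .$$
Testing with $(u_j-z_j)\eta(d)$ and summing gives
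$$\int\big(\eta W^2+d\,\eta'(d)|\nabla d|^2\big)=\int\eta\,\langle A\Phi,\Phi-z\rangle\le2\int_{\{d<|z|/2\}}R^2 .$$
The left integrand is at least $W^2/(2t)$ where $d\le t|z|$. It is at least $-2W^2$ where $t|z|<d<|z|/2$, because $|\nabla d|\le W$. Elsewhere it vanishes a.e. Thus
$$\int_{\{d\le t|z|\}}W^2\le4t\int_{\{d<|z|/2\}}(W^2+R^2).\tag{19}$$

On $\{R>0\}$ write $\hat\Phi=\Phi/R$. If $|\Phi(y)-\Phi(x)|<R(x)/2$, then $R(x)^2\le\frac43\langle\Phi(x),\hat\Phi(y)\rangle^2$. For fixed $y$, the integral of the right side in $x$ is $\frac43$, by orthonormality. Take $z=\Phi(x)$ in (19), multiply by $R(x)^2$, and integrate in $x$. We obtain
$$\iint_{\{|\Phi(y)-\Phi(x)|\le tR(x)\}}R(x)^2W(y)^2\le4t\cdot\frac43\cdot2l\le11\,tl.\tag{20}$$

On $\{R>0\}$ define $\iota=(\hat\Phi,\log R)\in\mathbb R^{l+1}$, and let $\varrho(x,y)=|\iota(x)-\iota(y)|$. Consider the measure
$$d\Pi=a(x)^2a(y)^2\langle\hat\Phi(x),\hat\Phi(y)\rangle^2\,dm(x)\,dm(y).$$
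Its total mass is at most $\iint\langle\Phi(x),\Phi(y)\rangle^2=l$. If $\varrho\le s\le\frac1{12}$, then $|\Phi(y)-\Phi(x)|\le3sR(x)$. By (20) and the mass bound, $\Pi(\varrho\le s)\le33sl$ for every $s>0$. Consequently, for $\varepsilon>0$,
$$\int e^{-\varrho^2/\varepsilon^2}d\Pi\le33l\int_0^\infty\frac{2s^2}{\varepsilon^2}e^{-s^2/\varepsilon^2}ds\le30\,\varepsilon l.\tag{21}$$

**Step 3: test functions.** Let $0<\varepsilon\le1$. For $z\in\mathbb R^{l+1}$, let $g(z)$ be the positive unit vector of $L^2(\mathbb R^{l+1})$ proportional to $\exp(-|\cdot-z|^2/\varepsilon^2)$. Then
$$\langle g(z),g(z')\rangle=e^{-|z-z'|^2/(2\varepsilon^2)},$$
so $g$ is $\varepsilon^{-1}$-Lipschitz.

Define the Hilbert-space-valued map $F=a\,\hat\Phi\otimes g(\iota)$, with $F=0$ where $R=0$. It is a Lipschitz function of $(\Phi,W)$, so its coordinates $F_i$ in an orthonormal basis belong to $H^1$. We have $\sum_iF_i^2=a^2$. Since $\hat\Phi$ and $g(\iota)$ are unit vectors and $|\nabla\hat\Phi|\le|\nabla\iota|=W/R$,
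$$\sum_i\int|\nabla F_i|^2\le\int|\nabla a|^2+(1+\varepsilon^{-2})\int W^2\le\frac{4l}{\varepsilon^2}.$$

Let $\mathcal T$ be the integral operator with kernel $\langle F(x),F(y)\rangle$. By (21), its Hilbert–Schmidt norm is at most $\sqrt{30\varepsilon l}$. Expanding each $F_i$ in eigenfunctions gives
$$c_0l\le\sum_i\int F_i^2\le\sum_{j=0}^{k-1}\langle\mathcal Tu_j,u_j\rangle+\frac1{\mu_k}\sum_i\int|\nabla F_i|^2\le\sqrt{30\varepsilon kl}+\frac{4l}{\varepsilon^2\mu_k}.$$
Choose $\varepsilon=c_0^2l/(120k)$. The square root then equals $c_0l/2$, and so
$$\mu_k\le\frac8{c_0\varepsilon^2}=\frac{8\cdot120^2}{c_0^5}\Big(\frac kl\Big)^2 .$$
This proves Theorem C. ∎
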